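\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cH}{\mathcal{H}}\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}\newcommand{\cA}{\mathcal{A}}
\newcommand{\sx}{\mathsf{x}}\newcommand{\sL}{\mathsf{L}}
\newcommand{\be}{\mathbf{e}}\newcommand{\bp}{\mathbf{p}}\newcommand{\one}{\mathbf{1}}
\newcommand{\lle}{\preccurlyeq}\newcommand{\bs}{\backslash}
\DeclareMathOperator{\hgt}{ht}\DeclareMathOperator{\diag}{diag}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{A GL(3) converse theorem with an exceptional set of twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a converse theorem for ${\rm GL}(3)$ in which nothing is assumed about an arbitrary set of $O(Q^{2-\delta})$ character twists of conductor $q\leq Q$, and the other twists need to be holomorphic only up to height $q^\delta$. As an application we obtain a lower bound, with the optimal exponent, for the number of twists with a low-lying pole of a non-automorphic quotient of Artin $L$-functions of degree three.
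\end{abstract}

\maketitle

\section{Introduction}

\subsection{Converse theorems}

Converse theorems recognize automorphic forms from the functional equations of their twisted $L$-functions. The model is Weil's theorem \cite{We} for ${\rm GL}(2)$. Its analogue for Euler products of degree three is due to Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS}; see also Miller and Schmid \cite{MS}. Following an idea of Venkatesh \cite{Ve}, Blomer and Leung \cite[Theorem 1.1]{BL} used the Kuznetsov formula to show that a sequence satisfying the ${\rm GL}(3)$ Hecke relations, the Ramanujan conjecture and the Voronoi formula is automorphic.

These results require \emph{every} member of a prescribed family of twists to be entire. One may thin out the family by conditions at finitely many primes \cite{CPS}, but no failures are allowed inside it. For ${\rm GL}(2)$, Booker \cite{Bo1} and Booker--Krishnamurthy \cite{BK} were able to admit poles, and for this reason quotients of $L$-functions are accessible when the degrees differ by two; see e.g.\ \cite{Ra}. Their arguments are special to degree two. We show that on ${\rm GL}(3)$ an arbitrary exceptional set of nearly full size is harmless.

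Let $\pi$ be an irreducible tempered representation of ${\rm GL}_3(\R)$ whose central character $\omega_\pi$ is trivial on $\R_{>0}$. Let $N\in\Q_{>0}$, and let $\omega$ be a Dirichlet character with $\omega(-1)=\omega_\pi(-1)$. Let $a(n),b(n)$ be sequences with
\begin{equation}\label{growth}
\sum_{n\leq X}\big(|a(n)|^2+|b(n)|^2\big)\ll_\varepsilon X^{1+\varepsilon},
\end{equation}
and put $L_a(s,\chi)=\sum_n a(n)\chi(n)n^{-s}$. For a primitive character $\chi$ whose conductor $q$ is prime to $N$ and to the modulus of $\omega$, the expected functional equation is
\begin{equation}\label{FE}
L_a(s,\chi)=\omega(q)\chi(-N)\tau(\chi)^3N^{1/2-s}q^{-3s}\gamma(s,\pi\otimes\chi_\infty)L_b(1-s,\bar\chi).
\end{equation}
Here $\chi_\infty\in\{1,{\rm sgn}\}$ has the parity of $\chi$, the gamma factor is taken with respect to $e(x)=e^{2\pi ix}$, and a constant root number is absorbed into $b$. We call $\chi$ \emph{$\delta$-good} if $L(s,\pi\otimes\chi_\infty)L_a(s,\chi)$ continues holomorphically to the rectangle
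$$|\Re s-1/2|\leq 1,\qquad |\Im s|\leq q^\delta,$$
if $|L_a(s,\chi)|\leq\exp(q^\delta)$ there, and if \eqref{FE} holds on the left edge.

\begin{thm}\label{thm1}
Assume \eqref{growth}. Suppose that, for some $\delta>0$ and $M\geq1$, all but $O(Q^{2-\delta})$ of the primitive characters of conductor $q\leq Q$, $(q,M)=1$, are $\delta$-good.

{\rm a)} The $a(n)$ are Fourier coefficients of an automorphic form of type $\pi$. That is, there is an ${\rm SL}_3(\R)$-equivariant map $W\mapsto F_W$ from the Whittaker model of $\pi$ to the smooth automorphic forms for a congruence subgroup containing the integral upper unipotent matrices $\cN(\Z)$, such that for $n\geq1$
$$\int_{\cN(\Z)\bs\cN(\R)}F_W(xg)e(-nx_{12}-x_{23})\,dx=\frac{a(n)}{n}W(\diag(n,1,1)g).$$

{\rm b)} If $a$ is multiplicative, there is an isobaric automorphic representation $\Pi$ of ${\rm GL}_3(\mathbb A_\Q)$ such that $L_a(s)$ and $L(s,\Pi)$ have the same Euler factors at almost all primes.

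{\rm c)} If at every prime $L_a$ and $L_b$ have the Euler factors of a tempered unramified representation of ${\rm GL}_3(\Q_p)$ and of its contragredient, then $\Pi$ has level one and $L_a(s)=L(s,\Pi)$.
\end{thm}

The hypotheses of \cite[Theorem 1.1]{BL} are those of part c) with all twists entire, since the Voronoi formula is equivalent to the twisted functional equations \cite{KZ}. To our knowledge Theorem \ref{thm1} is new even under the Hecke relations and the Ramanujan conjecture. No twist is required to continue to the whole plane. Part a) does not use an Euler product (cf.\ the problem posed in \cite{Bo2}), and in part b) the Euler factors may have any shape. The following application needs this.

\begin{cor}\label{cor}
Let $\theta$ be a virtual Artin character of $\Q$ of degree $3$ with $|\theta(c)|\leq3$, where $c$ is complex conjugation. Then either $L(s,\theta)$ agrees at almost all primes with an automorphic $L$-function on ${\rm GL}(3)$, or for every $\varepsilon>0$ there are arbitrarily large $Q$ with the following property: for more than $Q^{2-\varepsilon}$ primitive $\chi$ of conductor $q\leq Q$, the completed $L$-function of $\theta\otimes\chi$ has a pole with $|\Im s|\leq q^\varepsilon$.
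\end{cor}

For example, let $K,K'$ be totally real fields of degrees $n+3$ and $n$, with $K'$ not contained in the normal closure of $K$. At a prime that splits completely in $K$ but not in $K'$, the Euler factor of $\zeta_K/\zeta_{K'}$ has a zero. So the second alternative holds. For the characters in question, $L(s,\chi\circ N_{K'/\Q})$ has a zero of height at most $q^\varepsilon$ that is not cancelled by $L(s,\chi\circ N_{K/\Q})$.

There are $\asymp Q^2$ characters in total, so the exponent $2$ is optimal in both statements. We expect that even a positive proportion of exceptions can be allowed, but we do not prove this. We also cannot replace \eqref{growth} by arbitrary polynomial growth.

\subsection{The method}

As in \cite{JPSS}, we build from $a$ and $b$ two functions $U$ and $V$ on ${\rm SL}_3(\R)$, invariant under arithmetic subgroups of the two maximal parabolics. For a fixed lattice, $U$ is a function of a rational line in $\mathbb P^2$ and $V$ is a function of a rational point. The functional equations say roughly that $U=V$ when the point lies on the line. The incidence graph has a spectral gap, so even an approximate equality should force both functions to be nearly constant, that is, to depend only on the lattice.

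The difficulty is that a small set of characters might carry most of the mass. The Voronoi formula modulo $q\asymp Q$ relates two sums whose lengths have product $Q^3$. In the balanced range the large sieve gives only a second moment, which does not rule this out. We therefore use only the lengths $Q^{1+\eta}$ and $Q^{2-\eta}$, and only in the direction that expresses the short sum by the long one. By duality the error is then controlled by a fourth moment of short polynomials, which is available. Imprimitive characters, about which nothing is assumed, are removed by a sieve.

In Section \ref{sec2} we define a vector space $\cS$ of pairs of sequences satisfying almost all Voronoi formulae, functions $U_W$ attached to them, and a finite-dimensional space $\cA$ of automorphic realizations of $\pi$ for a congruence group $\Gamma$. Taking Fourier coefficients embeds $\cA$ into $\cS$. The next theorem gives an embedding in the other direction. It plays the role of the resonance formulae in \cite{Ve} and \cite[Theorem 1.2]{BL}.

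\begin{thm}\label{thm2}
Let $(\alpha,\beta)\in\cS$, and let $\psi\in C_c^\infty(\R^3\setminus\{0\})$ have integral $1$. As $Y\to\infty$, the functions
$$Y^{-3}\sum_{\gamma\in\Gamma_P\bs\Gamma}U_W(\gamma g)\,\psi(e_3^\top\gamma g/Y)$$
converge in $L^2_{\rm loc}$ to a limit $F_W$ that is independent of $\psi$. We have $F\in\cA$, and $F=0$ only if $\alpha=\beta=0$.
\end{thm}

\section{Automorphic forms on ${\rm GL}(3)$}\label{sec2}

\subsection{Groups and lattices}\label{sec21}

Let $G={\rm SL}_3(\R)$, let $n_{ij}(t)$ be the elementary matrices, and let $P$ and $P'$ be the stabilizers of the row $e_3^\top$ and the column $e_1$. A $2\times2$ matrix $\gamma$ is placed in the upper left corner, and $\gamma'$ is the same matrix in the lower right corner.

Enlarge $M$ so that it is divisible by the numerator and denominator of $N$, by the modulus of $\omega$, and by all primes up to an absolute constant $\ell_0\geq5$ chosen in Section \ref{sec4}. Fix a unit $k_0\not\equiv\pm1\pmod M$. From now on $k$ denotes an integer $\equiv k_0\pmod M$, so $|k|>1$. Put
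$$\Gamma=\{\gamma\in{\rm SL}_3(\Z):\gamma_{ii}\equiv1,\ \gamma_{21}\equiv\gamma_{32}\equiv0\ ({\rm mod}\ M),\ \gamma_{31}\equiv0\ ({\rm mod}\ M^2)\}.$$
This group contains $\cN(\Z)$ and $\Gamma(M^2)$, and it is normalized by $n_{13}(1/M)$. Both $\Gamma_P=\Gamma\cap P$ and $\Gamma_{P'}=\Gamma\cap P'$ are of the form $\Gamma_1(M)\ltimes\Z^2$. The outer automorphism of $G$ exchanges $P$ and $P'$. Hence each definition and statement for $P$ has a mirror image, which we mark with a prime.

To $g\in G$ we attach the lattice $\Lambda=g^{-1}\Z^3$, the vector $\sx=g^{-1}e_1$ and the dual vector $\sL=e_3^\top g$. If the Iwasawa torus component of $g$ is proportional to $\diag(y_1y_2,y_2,1)$, then
$$y_1=|\sL|/|\sx|^2,\qquad y_2=|\sx|/|\sL|^2,\qquad y_1y_2^2=|\sL|^{-3},$$
and Haar measure is $(y_1y_2)^{-2}dx\,d^\times y\,d\kappa$.

Let $1/\hgt(g)$ be the length of the shortest non-zero vector of $\Lambda$ or its dual. Let $\lambda_2(g)$ be the second minimum of the planar lattice $\Lambda\cap\sL^\perp$. This planar lattice has covolume $|\sL|$ and $O(1+X^2/|\sL|)$ primitive vectors of length at most $X$, and
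\begin{equation}\label{lam}
\lambda_2\ll\max(|\sx|,|\sL|/|\sx|),\qquad \lambda_2\ll|\sL|\hgt.
\end{equation}
Conversely, if $|\sL|\asymp Y\geq1$ and $\lambda_2\ll Y^2$, then all non-zero vectors of $\Lambda$ have length $\gg1/Y$, and $\hgt\ll Y^2$.

Let $\mathfrak B=\{X\leq|\sx|\leq2X,\ Y\leq|\sL|\leq2Y\}\subset G$. We use the norms
$$\|f\|_Y^2=Y^{-3}\int_{\Gamma_P\bs G,\ Y\leq|\sL|\leq2Y}|f|^2,\qquad \|f\|_{X,Y}^2=(XY)^{-2}\int_{\cN(\Z)\bs\mathfrak B}|f|^2,$$
and the mirror norm $\|f\|_X'$. For $\Gamma_P$-invariant $f$, unfolding gives
\begin{equation}\label{boxnorm}
\|f\|_{X,Y}^2\ll(1+Y/X^2)\|f\|_Y^2.
\end{equation}

As in \cite{BL}, $A\lle B$ means $A\ll_{\varepsilon,C}Z^\varepsilon B+Z^{-C}$ for all $\varepsilon,C>0$, where $Z$ is the largest parameter in play. A quantity $O_C(Z^{-C})$ is \emph{negligible}.

\subsection{Fourier coefficients}

For smooth $f$ on $\cN(\Z)\bs G$, let $f_{k,l}$ be the component that transforms by $e(ks+lt)$ under $n_{13}(s)n_{23}(t)$. Let $f^{j,k}$ be the component that transforms by $e(jr+ks)$ under $n_{12}(r)n_{13}(s)$. For fixed $k$ put $f_k=\sum_lf_{k,l}=\sum_jf^{j,k}$ and
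$$\mathbf f(l)(g)=f_{k,l}(n_{12}(-l/k)g),\qquad \mathbf f'(j)(g)=\int_\R f^{j,k}(n_{23}(t)g)\,dt.$$
These depend only on $l,j$ modulo $k$. Since $f^{j,k}(n_{23}(t)\,\cdot\,)$ has frequency $(j-kt,k)$, we obtain
\begin{equation}\label{FT}
\mathbf f(l)=\sum_{j\bmod k}e(-jl/k)\,\mathbf f'(j).
\end{equation}
For $\chi$ primitive modulo $|k|$, let $f_{k,\chi}$ be the part of $f_k$ obtained by projecting $l\mapsto\mathbf f(l)$ orthogonally onto $\bar\chi$.

Every $W$ in the smooth Whittaker model of $\pi$ satisfies \cite[\S15.2]{Wa}
\begin{equation}\label{Wbound}
W(g)\ll_{\varepsilon,C}(y_1y_2)^{1-\varepsilon}(1+y_1+y_2)^{-C}.
\end{equation}
Let $\alpha,\beta$ be sequences on $\Z\setminus\{0\}$ that satisfy the analogue of \eqref{growth}. Put $\phi=\sum_n\phi_n$ and $\phi'=\sum_m\phi_m'$, where
$$\phi_n(g)=\frac{\alpha(n)}{|n|}W(\diag(n/M,1,1)g),\qquad \phi'_m(g)=\frac{\beta(m)}{|m|}W(\diag(1,1,M/m)g).$$
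For $(c,Ml)=1$ let $\gamma_{c,l}\in{\rm SL}_2(\Z)$ have lower row $(c,l)$ and upper left entry divisible by $M$. It is unique up to $n_{12}(M\Z)$ on the left. Define
$$U=U_W=\sum_{(k,l)=1}\phi(\gamma_{k,l}\,\cdot\,),\qquad V=V_W=\sum_{(j,k)=1}\phi'(\gamma'_{-k,j}\,\cdot\,).$$
The sums converge absolutely by \eqref{Wbound}. The matrices $\gamma_{k,l}$ fill one coset of $\Gamma_1(M)$, so $U$ is $\Gamma_P$-invariant. Likewise $V$ is $\Gamma_{P'}$-invariant.

By Parseval and unfolding, $\|U\|_Y^2=\sum_n\|\phi_n\|_Y^2$, where on the right $\Gamma_P$ is replaced by $\{x\in\cN(\Z):M\mid x_{12}\}$. By \eqref{Wbound} only $|n|y_1\lle1$ and $y_2\lle1$ matter, and
\begin{equation}\label{Unorm}
\|U\|_Y^2\lle Y^{-3}\sum_{|n|\lle Y^3}|\alpha(n)|^2\lle1.
\end{equation}

\subsection{Voronoi summation}

The following computation is classical; cf.\ \cite{JPSS,MS}. Put $w_k=\left(\begin{smallmatrix}0&-1/k\\k&0\end{smallmatrix}\right)$. If $\gamma_{k,l}$ has upper left entry $t$, then $\gamma_{k,l}n_{12}(-l/k)=n_{12}(t/k)w_k$. Hence $\mathbf U$ and $\mathbf V'$ are supported on the units modulo $k$, where
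\begin{equation}\label{Ul}
\mathbf U(l)(g)=\sum_ne\Big(\frac{n\overline{Ml}}k\Big)\phi_n(w_kg),\qquad
\mathbf V'(j)(g)=\sum_me\Big(-\frac{m\overline{Mj}}k\Big)\int_\R\phi'_m(w'_{-k}n_{23}(t)g)\,dt.
\end{equation}
Let $\tau_k(\chi)=\sum_{x\bmod k}\chi(x)e(x/k)$. We evaluate the Gauss sums using \eqref{FT}, and we use
$$\diag(1,1,1/\mu)\,w'_{-k}n_{23}(t)w_k^{-1}=\frac1k\left(\begin{smallmatrix}0&1&0\\0&0&1\\k^3/\mu&0&-k^2t/\mu\end{smallmatrix}\right).$$
For primitive $\chi$ this gives
\begin{equation}\label{defect}
\sum_{l\bmod k}\chi(l)(\mathbf U-\mathbf V)(l)(g)=\tau_k(\bar\chi)\,\Delta_{k,\chi}(\pi(w_kg)W),
\end{equation}
where
$$\Delta_{k,\chi}(W)=\sum_n\chi\Big(\frac nM\Big)\phi_n(1)-\frac{\chi(-1)\tau_k(\chi)^3\omega_\pi(k)}{M|k|^3}\sum_m\bar\chi\Big(\frac mM\Big)\beta(m)J\Big(\frac{Mk^3}m\Big),\qquad
J(y)=\int_\R W\left(\begin{smallmatrix}0&1&0\\0&0&1\\y&0&t\end{smallmatrix}\right)dt.$$

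Let $\mathsf h=\diag(1,0,0)\in\mathfrak{gl}_3$. We say that $(\alpha,\beta)$ belongs to $\cS$ if there are $0<\delta\leq1/2$, a constant $C$ and a continuous seminorm $\|\cdot\|_*$ such that all but $O(Q^{2-\delta})$ of the pairs $(k,\chi)$ with $|k|\leq Q$ satisfy
\begin{equation}\label{Sdef}
\Delta_{k,\chi}(W)\ll_A|k|^{C-A\delta}\sum_{j\leq A}\|\pi(\mathsf h)^jW\|_*\qquad\text{for all }W\text{ and }A\geq0.
\end{equation}
These pairs are \emph{good}, and the others are \emph{bad}. The set $\cS$ is a vector space.

\begin{lemma}\label{inS}
Under the hypotheses of Theorem \ref{thm1}, the pair
$$\alpha(n)=a(|n|/M),\qquad\beta(m)=\omega(k_0)N^{-1/2}b(N|m|/M)$$
lies in $\cS$. Here $a$ and $b$ vanish at non-integers.
\end{lemma}

\begin{proof}
Let $Z(s)$ and $\tilde Z(s)$ be the integrals of $W(\diag(y,1,1))$ and $J(y)$ against $\chi_\infty(y)|y|^{s-1}d^\times y$ over $\R^\times$. They converge for $\Re s>0$ and $\Re s<1$ respectively. We use the following facts from the local theory \cite{JPSS}, \cite[\S2]{Ja}. The quotient $Z(s)/L(s,\pi\otimes\chi_\infty)$ is entire, and $\tilde Z(s)=\gamma(s,\pi\otimes\chi_\infty)Z(s)$. In a fixed vertical strip, away from the poles, both $Z$ and $\tilde Z$ are $O(\|W\|_*(1+|s|)^{-2})$.

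Put $q=|k|$, so that $\omega(q)=\omega(k_0)\omega_\pi(k)$. By Mellin inversion, $2\pi iM\Delta_{k,\chi}(W)$ is the integral of $Z(s)$ times the left side of \eqref{FE} over $\Re s=3/2$, minus the integral of $Z(s)$ times the right side over $\Re s=-1/2$.

Let $\chi$ be $\delta$-good and $A\geq1$. Insert the factor $\exp(-(sq^{-\delta/2})^{4A})$ into both integrals. Cauchy's theorem on the rectangle shows that their difference is then $O_A(e^{-q^\delta}\|W\|_*)$. The inserted factor is $1+O(|s|^{4A}q^{-2A\delta})$ on both lines, and $\pi(\mathsf h)$ multiplies $Z$ and $\tilde Z$ by $1-s$. This gives \eqref{Sdef} with $\delta/2$ in place of $\delta$.
\end{proof}

\subsection{Automorphic pairs}

Call a Fourier coefficient along $n_{13}n_{23}$ of frequency $\xi\neq0$ \emph{degenerate} if it is left invariant under the stabilizer of the row vector $\xi$ in ${\rm SL}_2(\R)$. Let $\rho$ denote right translation. In the enveloping algebra put
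$$\mathfrak c=X_{23}^2X_{12}+X_{13}X_{23}(X_{11}-X_{22})-X_{13}^2X_{21}.$$

\begin{lemma}\label{cas}
We have $\pi(\mathfrak c)\neq0$. If $F\in C^\infty(\Gamma(d)\bs G)$ and all its coefficients of non-zero frequency are degenerate, then $\rho(\mathfrak c)F=0$.
\end{lemma}

\begin{proof}
The first claim follows from $(\pi(\mathfrak c)W)(1)=(2\pi i)^3W(1)$. Acting from the left on a function of frequency $\xi$, the element $\mathfrak c$ is $(2\pi i)^2$ times the derivative along $(\xi_2,-\xi_1)^\top\xi$, and this matrix generates the stabilizer of $\xi$. So $\mathfrak c$ annihilates $F$ from the left. The same is then true for all $\Gamma(d)$-conjugates of $\mathfrak c$, and by Zariski density for all $G$-conjugates. Finally, $\rho(\mathfrak c)F(g)$ is the left derivative by ${\rm Ad}(g)\mathfrak c$ at $g$.
\end{proof}

Let $\cA$ be the space of continuous $G$-equivariant maps $W\mapsto F_W\in C^\infty(\Gamma\bs G)$ with
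$$F_W(n_{13}(1/M)g)=e(k_0/M)F_W(g),\qquad\int_{\hgt\leq H}|F_W|^2\lle1.$$
The $F_W$ have moderate growth by Sobolev's inequality. So $\cA$ is finite-dimensional by Harish-Chandra's theorem \cite{HC}.

Let $F\in\cA$. For $(k,l)=1$ we have $F_{k,l}=\phi(\gamma_{k,l}\,\cdot\,)$ with a single function $\phi$ of period $M$ in $x_{12}$. By uniqueness of Whittaker functionals \cite{Sha}, $\phi=\phi_0+\sum_{n\neq0}\phi_n$, where $\phi_0$ is degenerate and the $\phi_n$ belong to a sequence $\alpha$ as above. The mirror construction gives $\beta$.

\begin{lemma}\label{Cinj}
The map $F\mapsto(\alpha,\beta)$ is an injection $\cA\to\cS$.
\end{lemma}

\begin{proof}
For primitive $\chi$, the sum $\sum_l\chi(l)\mathbf F(l)$ involves only units $l$ and, by \eqref{FT}, only units $j$. Degenerate terms are constant in $l$ or $j$, and they drop out because $|k|>1$. Hence $\Delta_{k,\chi}=0$.

For the growth condition, integrate $|\phi|^2$ over $y_1\asymp Y^{-3}$, $y_2\asymp1$. For suitable $W$ this gives
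$$Y^{-3}\sum_{|n|\asymp Y^3}|\alpha(n)|^2\ll\max_{Y'\asymp Y}\|F_W\one_{\lambda_2\ll Y^2}\|_{Y'}^2.$$
By Subsection \ref{sec21}, each lattice occurring here has height $O(Y^2)$ and has $O(Y^3)$ dual vectors of length $\asymp Y$. So the right side is $\lle1$.

Now suppose $\alpha=\beta=0$. We show by induction on $m=(k,l)$ that every $F_{k,l}$ is degenerate; then $F=0$ by Lemma \ref{cas} and the irreducibility of $\pi$. Let $m>1$. The coefficients with $(k,l)=m$ equal $\phi^{(m)}(\gamma_{k/m,l/m}\,\cdot\,)$ for one function $\phi^{(m)}=\sum_{n\in\Z}\phi^{(m)}_n$. Take $k=mp$ with $p$ a large prime, and let $\chi$ be non-principal modulo $p$. Consider
$$\Sigma=\sum_{l\bmod k}\chi(l)e(l/m)\mathbf F(l).$$
By \eqref{FT}, $\Sigma$ is a multiple of $\sum_{j\equiv p\,(m)}\bar\chi(j)\mathbf F'(j)$. This vanishes, since $\mathbf F'$ is constant on the units.

On the other hand, if $(k,l)<m$, then by induction $\mathbf F(l)$ depends only on $(k,l)$. So the classes $l\not\equiv0\pmod m$ contribute nothing to $\Sigma$. The class $m\mid l$ contributes a non-zero multiple of $\sum_n\chi(n)\phi_n^{(m)}(w_pg)$. Since $g$ is arbitrary, $\phi_n^{(m)}=0$ for $p\nmid n$. Letting $p\to\infty$ completes the induction.
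\end{proof}

\section{Beginning of the proof of Theorem \ref{thm2} -- mean values}\label{sec3}

Fix $(\alpha,\beta)\in\cS$ and $W$. In this section $X,Y\gg1$ and $Q=XY$.

\subsection{Averages}

Suppose a function is invariant under a congruence subgroup of one of $\cN,P,P',{\rm SL}_3$. By strong approximation, left translation by the rational points of that group extends to a smooth action of its finite adelic points. Let $\be,\be',\bp$ be the averages over $\Gamma_P,\Gamma_{P'},\Gamma$. They are products of local projections $\be_\ell,\be'_\ell,\bp_\ell$ over the primes $\ell$. Operators at different primes commute.

For $\psi$ Lipschitz on the shell $1\leq|z|\leq2$ in $\R^3$ and zero elsewhere, put
$$E_X^\psi f(g)=\frac{c_0|\sL|}{X^2}\sum_{\gamma\in\cN(\Z)\bs\Gamma_P}f(\gamma g)\psi\Big(\frac{\sx(\gamma g)}X\Big),\qquad
\Theta_Y^\psi f(g)=\frac{c_1}{Y^3}\sum_{\gamma\in\Gamma_P\bs\Gamma}f(\gamma g)\psi\Big(\frac{\sL(\gamma g)}Y\Big).$$
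These are sums over primitive lattice vectors subject to fixed congruences, and $1/c_0,1/c_1$ are the densities of such vectors. For $Y\leq X^2$, Cauchy--Schwarz gives
\begin{equation}\label{Ebound}
\|E_X^\psi f\|_Y\ll\|f\|_{X,Y}.
\end{equation}
Let $\cR\psi(\sL)$ be the integral of $\psi$ over the plane $\sL^\perp$.

\begin{lemma}\label{equi}
{\rm a)} If $f$ is invariant under $\cN(\Z)$ and $P\cap\Gamma(d)$, then on $\lambda_2\leq X$ we have
$$E_X^\psi f=\cR\psi\cdot\be f+O\big(d^{O(1)}\|\psi\|_{\rm Lip}(\lambda_2/X)^{1/2}\,\be|f|\big).$$
{\rm b)} If $f$ is invariant under $\Gamma_P$ and $\Gamma(d)$, then on $\hgt\leq Y$ we have
$$\Theta_Y^\psi f=\Big(\int\psi\Big)\bp f+O\big(d^{O(1)}\|\psi\|_{\rm Lip}(\hgt/Y)^{1/2}\,\bp|f|\big).$$
\end{lemma}

\begin{proof}
We may assume $M^2\mid d$. Then $f(\gamma g)$ depends only on the class of the lattice vector modulo $d$. So we must count primitive vectors of size $X$ in a residue class of a lattice of rank $r\in\{2,3\}$, with covolume $v$ and last minimum $\lambda\ll X$.

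Discard the hyperplane spanned by the first $r-1$ vectors of a reduced basis. It contains a proportion $O(\lambda/X)$ of the vectors. Of the remaining vectors, $O(X^rt^{-r}/v)$ are divisible by $t$, uniformly in $t$. Now apply M\"obius inversion. For $t\leq(X/\lambda)^{1/2}$ compare the sum with an integral, with error $O(\|\psi\|_{\rm Lip}t\lambda/X)$ times $X^rt^{-r}/v$. Estimate the larger $t$ trivially.
\end{proof}

\subsection{A sieve}

Let $\ell\nmid M$. On $\cN(\Z_\ell)$-invariant vectors, let $\Pi_\ell^0$ be the average over $n_{13}(\ell^{-1}\Z_\ell)$. Let $\Pi_\ell$ and $\Pi'_\ell$ be $\Pi^0_\ell$ followed by the average over $n_{23}(\ell^{-1}\Z_\ell)$ and $n_{12}(\ell^{-1}\Z_\ell)$ respectively. Let $I_\ell$ be the orthogonal projection onto the sum of the ranges of $\Pi_\ell$ and $\Pi_\ell'$.

All four operators kill $f_k$ if $\ell\nmid k$. If $\ell\mid k$, then $\Pi_\ell$ restricts $\mathbf f$ to $\ell\mid l$, and $\Pi'_\ell$ averages $\mathbf f$ over $l+(k/\ell)\Z$. Thus $\prod_\ell(1-I_\ell)f_k=\sum_\chi f_{k,\chi}$, the sum being over primitive characters.

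The Heisenberg group of order $\ell^3$ acts on the range of $\Pi^0_\ell$, and $I_\ell$ belongs to its group algebra. In an irreducible representation of this group, $\Pi_\ell$ and $\Pi_\ell'$ either commute or project onto two lines whose angle has cosine $\ell^{-1/2}$. Hence
\begin{equation}\label{Ibound}
\Pi_\ell\leq I_\ell\leq\Pi^0_\ell,\qquad I_\ell\leq4(\Pi_\ell+\Pi_\ell').
\end{equation}

Put $\sigma_\ell=(1+1/\ell)(1-\Pi_\ell^0)$. A proportion $1/(\ell+1)$ of the non-zero vectors in $\mathbb F_\ell^2$ have first coordinate zero. Therefore
\begin{equation}\label{sig}
\be_\ell\sigma_\ell\be_\ell=(1-\Pi_\ell)\be_\ell,\qquad\|\Pi_\ell^0(1-\Pi_\ell)\be_\ell\|\leq\ell^{-1/2},\qquad\sigma_\ell I_\ell=0.
\end{equation}

Fix a smooth real $\varpi$ that is $1$ on $[0,1]$ and $0$ on $[2,\infty)$. With $d$ squarefree and prime to $M$, and $I_d=\prod_{\ell\mid d}I_\ell$, define
$$A_D=\sum_d\varpi\Big(\frac d{2D}\Big)\prod_{\ell\mid d}(\sigma_\ell-1),\qquad B_D=\sum_d\varpi\Big(\frac dD\Big)\mu(d)I_d,\qquad\Omega_D=A_DB_D.$$
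The operator $A_D$ imitates the truncated Ramanujan expansion of the von Mangoldt function. It multiplies $f_k$ by a number $O((|k|D)^\varepsilon)$. Moreover, $\Omega_D$ is a combination of $D^{O(1)}$ translations by elements of $\cN(\Q)$, with denominators and coefficients at most $D^{O(1)}$. These translations preserve $\sx$ and $\sL$, and change $\hgt$ by a factor at most $D^{O(1)}$.

We claim that
\begin{equation}\label{sieve}
\be\,\Omega_DU=U.
\end{equation}
Since $\Pi_\ell U=0$, the first identity in \eqref{sig} shows that the term with indices $d_1$ in $A_D$ and $d_2$ in $B_D$ vanishes unless $d_1\mid d_2$. By the third identity, the sum over $d_1\mid d_2$ is $\sum_{d_1\mid d_2}\mu(d_1)$ times a term independent of $d_1$. So only $d_2=1$ survives.

\subsection{Imprimitive characters, small moduli and good characters}

Let $f$ be $U$ or $V$, and let $a$ be diagonal. At the point $n_{12}(x)a$, the right derivatives $X_{13}$ and $X_{23}$ multiply $\mathbf f(l)$ by $2\pi iky_1y_2$ and $2\pi ikxy_2$. All derivatives of $f$ are of the same form as $f$. Hence, up to a negligible error in $\|\cdot\|_{X,Y}$, we may assume
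\begin{equation}\label{range}
|k|\lle Q,\qquad |x|/y_1\lle Q/|k|.
\end{equation}

Put $y=Y/X^2$. For $h\in w_k\mathfrak B$ the point $x_{12}+iy_1$ lies in a disc of diameter $O(1/(k^2y))$ tangent to $\R$ at $0$. Thus
\begin{equation}\label{horo}
x_{12}(h)\ll\min\big((k^2y)^{-1},\ (y_1(h)/k^2y)^{1/2}\big).
\end{equation}
In integrals over $w_k\mathfrak B$, the coordinates $x_{13},x_{23}$ run over a period cell of volume one.

\begin{lemma}\label{imprim}
For $y\leq1$, $D\geq1$ and $1\leq K\leq Q$ we have
$$\sum_{d>D}\|I_dU\|_{X,Y}^2\lle y+\frac1D,\qquad\sum_{|k|\leq K}\|U_k\|_{X,Y}^2\lle y+\Big(\frac KQ\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
Consider the function $e(n\overline{Ml}/k)$ on the units, as in \eqref{Ul}. If $\ell^2\mid k$, then $I_\ell$ fixes it for $\ell\mid n$ and kills it otherwise. If $\ell\,\|\,k$, then $I_\ell$ replaces its $\ell$-component by the mean value over the units. So for $d\mid k$ and $r=(n,d)$, the operator $I_d$ turns it into
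$$c\cdot e\Big(\frac{(n/r)\,t(l)}{k/d}\Big),\qquad|c|\leq\frac1{\varphi(d/r)}.$$
Here $c$ and the unit $t(l)$ modulo $k/d$ depend on $n$ only through $r$, and each value of $t(l)$ occurs at most $d$ times.

The function $\Phi=\sum_{(n,d)=r}\phi_n$ has period $M/r$ in $x_{12}$. We have to integrate $|\Phi|^2$ over the translates of $w_k\mathfrak B$ by $Mtd/(rk)$. For $|k|\asymp K_1$ these shifts are $\gg d^2/(rK_1^2)$ apart. By \eqref{horo} each point is covered $O(1+r/(d^2y))$ times. Since $(XY)^{-2}=yY^{-3}$, we obtain
$$\sum_{|k|\asymp K_1}\|I_dU_k\|_{X,Y}^2\lle\sum_n\frac{r^2}{d^2}\cdot d\cdot\frac yr\Big(1+\frac r{d^2y}\Big)\|\phi_n\|_Y^2=\sum_n\Big(\frac{y\,(n,d)}d+\frac{(n,d)^2}{d^3}\Big)\|\phi_n\|_Y^2.$$
Summing over $D<d\lle Q$ and using \eqref{Unorm} gives the first bound.

For the second bound, cut $\phi$ at $y_1=Q/(KY^3)$. Above this height only $|n|\lle Y^3K/Q$ matter, and the contribution is $\lle K/Q$ by \eqref{boxnorm} and \eqref{Wbound}. Below it we use the same covering argument with $d=1$ and the second bound in \eqref{horo}. The contribution is $\lle y+K(yQ/KY^3)^{1/2}=y+(K/Q)^{1/2}$.
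\end{proof}

\begin{lemma}\label{good}
The sum of $\|(U-V)_{k,\chi}\|_{X,Y}^2$ over the good pairs with $|k|\geq Q^{1-\delta/10}$ is negligible.
\end{lemma}

\begin{proof}
Let $g=n_{12}(x)a\kappa\in\mathfrak B$ satisfy \eqref{range}. Then ${\rm Ad}(w_kg)^{-1}\mathsf h$ has size $\ll1+|x|/y_1\lle Q^{\delta/10}$. Since $\pi$ has moderate growth, \eqref{Sdef} gives
$$\Delta_{k,\chi}(\pi(w_kg)W)\ll_AQ^{C'}(Q^{\delta/5}|k|^{-\delta})^A$$
with $C'$ independent of $A$. Now use \eqref{defect}.
\end{proof}

\subsection{The exceptional set}

Cauchy--Schwarz, the large sieve \cite[Theorem 7.13]{IK} applied to the square of the polynomial, and the divisor bound give
\begin{equation}\label{L4}
\sum_{\substack{(k,\chi)\text{ bad}\\|k|\lle Q}}\Big|\sum_{0<|n|\leq Z}c_n\chi(n)\Big|^2\lle Q^{1-\delta/2}(Q+Z)\sum_n|c_n|^2.
\end{equation}
This is useful only when $Z$ is not much larger than $Q$, which dictates the ranges in the next lemma.

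\begin{lemma}\label{step}
There is an absolute $c>0$ with the following property. Let $\psi$ be fixed and smooth, let $X=Y^2/R$ with $1\leq R\leq Y^{\delta/2}$, and let $1\leq D\leq Y^c$. Then
$$\big\|(\cR\psi\cdot U-E_X^\psi\Omega_DV)\one_{\lambda_2\leq Y^{4/3}}\big\|_Y\lle D^{-1/2}+R^{-1/2}+Y^{-\delta/20}.$$
\end{lemma}

\begin{proof}
By Lemma \ref{equi}a) and \eqref{sieve}, we may replace $\cR\psi\cdot U$ by $E_X^\psi\Omega_DU$, with an error $\lle D^{O(1)}Y^{-1/5}$.

Put $K=Q^{1-\delta/10}$. The operator $B_D$ differs from $\prod_\ell(1-I_\ell)$ only in terms with $d>D$, and $\lle1$ of these act on each $k$. We apply Lemma \ref{imprim}, its mirror image (where $y$ becomes $1/R$), Lemma \ref{good} and \eqref{Ebound}. It then remains to bound $E_X^\psi\mathcal D$, where
$$\mathcal D=A_D\sum_{\substack{(k,\chi)\text{ bad}\\K\leq|k|\lle Q}}(U-V)_{k,\chi},\qquad\|\mathcal D\|_{X,Y}\lle1.$$

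Pair $E_X^\psi\mathcal D$ with a $\Gamma_P$-invariant function $f$ with $\|f\|_Y=1$, and unfold. Only the components $f_{k,\chi}$ matter. So we may assume $f=\sum_{(k,l)=1}\sum_{n\neq0}\tilde\phi_n(\gamma_{k,l}\,\cdot\,)$, where $\tilde\phi_n$ transforms under $\cN(\R)$ like $\phi_n$.

All right derivatives of $E_X^\psi\mathcal D$ have norm $\lle1$. Hence its components with $|n|y_1>Y^\varepsilon$ or $y_2>Y^\varepsilon$ are negligible, and we may assume $|n|\lle Y^3=QR$. By \eqref{Ul}, \eqref{horo} and \eqref{L4},
\begin{align*}
\sum_{\substack{(k,\chi)\text{ bad}\\K\leq|k|\lle Q}}\|f_{k,\chi}\|_{X,Y}^2
&=\frac y{Y^3}\sum_{k,\chi}\frac{|k|}{\varphi(|k|)}\int_{w_k\mathfrak B}\Big|\sum_n\chi(n)\tilde\phi_n\Big|^2\\
&\lle\frac{Q^{1-\delta/2}\cdot QR}{K^2}=RQ^{-3\delta/10}\leq Y^{-\delta/10}.
\end{align*}
The lemma follows from Cauchy--Schwarz.
\end{proof}

\begin{lemma}\label{vanish}
Suppose that for some $W\neq0$, some $c>0$ and all large $Y$ we have
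$$\|U\one_{\lambda_2\leq Y^{4/3}}\|_Y+\|V\one_{\lambda'_2\leq Y^{4/3}}\|'_Y\ll Y^{-c}.$$
Then $\alpha=\beta=0$.
\end{lemma}

\begin{proof}
Let $X=RY^2$ with $R\geq X^\eta$ for some fixed $\eta>0$. We first show
\begin{equation}\label{coerc}
Y^{-3}\sum_{|n|\asymp Y^3}|\alpha(n)|^2\lle R\max_{X'\asymp X}\big(\|V\one_{\lambda_2'\ll X}\|'_{X'}\big)^2.
\end{equation}
Let $h=\diag(Y^{-2},Y,Y)h_1$, with $h_1$ near a point where $W(\diag(\pm1/M,1,1)h_1)\neq0$. Then $\phi_n(h)$ is negligible unless $|n|\lle Y^3=Q/R$. Moreover $|\phi_n(h)|\gg|\alpha(n)|Y^{-3}$ when $\pm n/Y^3$ is near $1$.

Orthogonality of characters to prime moduli $k\asymp Q$, together with \eqref{L4}, gives
$$Q^2\sum_n|\phi_n(h)|^2\lle\sum_{\substack{(k,\chi)\text{ good}\\k\asymp Q}}\Big|\sum_n\chi(n)\phi_n(h)\Big|^2.$$
Integrate over these $h$ and over $x_{13},x_{23}$, a set of volume $\asymp Y^3$. The point $w_k^{-1}h$ has $|\sx|\asymp X$ and $|\sL|\asymp Y$. By Lemma \ref{good}, the left side of \eqref{coerc} is therefore $\lle\max\|V\|_{X',Y'}^2$, taken over $X'\asymp X$ and $Y'\asymp Y$. The mirror images of \eqref{lam} and \eqref{boxnorm} now give \eqref{coerc}.

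Apply \eqref{coerc} and its mirror image with $R$ a small power of $X$. The hypothesis gives
$$\sum_{|n|\leq Z}\big(|\alpha(n)|^2+|\beta(n)|^2\big)\ll Z^{1-\kappa}$$
for some $0<\kappa\leq 1/2$. By \eqref{Unorm} the right side of \eqref{coerc} is then $\lle RX^{-3\kappa}$, so $\kappa$ may be replaced by $\min(3\kappa/2,1/2)$. After finitely many repetitions $\kappa=1/2$. Now fix $Y$ and let $X\to\infty$. The right side of \eqref{coerc} is $\lle X^{-1/2}$, so $\alpha=0$. In the same way $\beta=0$.
\end{proof}

\section{The spectral gap}\label{sec4}

Let $\cH=L^2({\rm SL}_3(\Q)\bs{\rm SL}_3(\mathbb A))$. It is the completion of $\bigcup_dL^2(\Gamma(d)\bs G)$ for the norm $\|F\|^2=\int_{\Gamma\bs G}\bp|F|^2$. Let $\cH_0$ be the orthogonal complement of the constants and of the Eisenstein series induced from characters of the maximal parabolics. These functions have no Whittaker coefficients. So by Lemma \ref{cas},
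\begin{equation}\label{gen}
\rho(\mathfrak c)\rho(f_0)\cH\subset\cH_0\qquad(f_0\in C_c^\infty(G)).
\end{equation}

Each $\Gamma(d)\bs G$ is a component of an adelic quotient of ${\rm GL}_3$. By the spectral decomposition and \cite{MW}, $\cH_0$ is built from cusp forms and from Eisenstein series with unitary cuspidal data. Their Satake parameters at an unramified prime $\ell$ satisfy $\ell^{-2/5}\leq|t_i|\leq\ell^{2/5}$ by \cite{LRS}.

The average over the double coset of $\diag(\ell,1,\ell^{-1})$ has eigenvalue $O(\ell^{-2}\max|t_i/t_j|)$. The operator $\bp_\ell\Pi_\ell\bp_\ell$ is $\ell^{-2}\bp_\ell$ plus $1-\ell^{-2}$ times this average. With \eqref{Ibound} we obtain
\begin{equation}\label{LRS}
\|\Pi_\ell\bp_\ell\|+\|\Pi'_\ell\bp_\ell\|+\|I_\ell\bp_\ell\|\ll\ell^{-3/5}\quad\text{on }\cH_0.
\end{equation}
All implied constants in this section are absolute.

\begin{lemma}\label{gap}
We have $\|\be\be'-\bp\|\leq\lambda$ for an absolute $\lambda<1$. For $\ell\nmid M$ we have $\|\be_\ell\be'_\ell-\bp_\ell\|\ll\ell^{-1/2}$.
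\end{lemma}

\begin{proof}
The first bound is a bounded generation argument in the style of Shalom \cite{Sh}. Locally, $n_{31}(M^2t)$ is a commutator of $n_{32}(Mt)$ and $n_{21}(M)$. By Gaussian elimination, every element of the closure of $\Gamma$ in ${\rm SL}_3(\hat\Z)$ is therefore a product of at most $r=10$ elements of the closures of $\Gamma_P$ and $\Gamma_{P'}$. Let $v=\be'v$ be a unit vector with $\bp v=0$. Some group element moves $v$ by at least $\sqrt2$, while each factor moves it by at most $2\|v-\be v\|$. Hence $\|\be v\|^2\leq1-1/(2r^2)$.

For the second bound it suffices to treat the regular representation of ${\rm SL}_3(\Z_\ell)$. Let $f$ be a locally constant function of mean zero on the primitive vectors of $\Z_\ell^3$, extended by zero. Its average over the primitive vectors of the plane $\sL^\perp$ is $(1-\ell^{-2})^{-1}\int_{\Q_\ell}\hat f(t\sL)\,dt$. The range $|t|\leq1$ contributes nothing. By Plancherel, the range $|t|=\ell^j$ contributes $O(\ell^{-j/2}\|f\|)$ to the $L^2$-norm in $\sL$.
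\end{proof}

Put $T_D=\be\Omega_D\be'$ and $T_D'=\be'\Omega_D\be$.

\begin{lemma}\label{TD}
On $\cH_0$ we have $\|T_{2D}-T_D\|\ll D^{-1/40}$.
\end{lemma}

\begin{proof}
Consider
$$T(s,t)=\be\prod_{\ell\leq8D,\ \ell\nmid M}\big(1+\ell^{-s}(\sigma_\ell-1)\big)\big(1-\ell^{-t}I_\ell\big)\,\be'.$$
By \eqref{sig} its factor at such a prime $\ell$ is
$$\be_\ell\be_\ell'+\ell^{-s}\mathfrak a-\ell^{-t}(1-\ell^{-s})\mathfrak b,\qquad\mathfrak a=\be_\ell(\sigma_\ell-1)\be'_\ell,\quad\mathfrak b=\be_\ell I_\ell\be'_\ell.$$
For $S\in\{\Pi^0_\ell,I_\ell\}$ we have
$$\be_\ell S\be_\ell'=\Pi_\ell\be_\ell\be'_\ell+\be_\ell(1-\Pi_\ell)\Pi_\ell^0S\be'_\ell.$$
This has norm $O(\ell^{-1/2})$ by Lemma \ref{gap}, \eqref{LRS} and \eqref{sig}. So $\|\mathfrak a\|+\|\mathfrak b\|\ll\ell^{-1/2}$. Moreover $\mathfrak a\bp_\ell=-\Pi_\ell\bp_\ell$ and $\bp_\ell\mathfrak a=-\bp_\ell\Pi'_\ell$.

Let $\Re s,\Re t\geq-1/40$. By \eqref{LRS}, with respect to $\bp_\ell\oplus(1-\bp_\ell)$ the local factor has the block form
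$$\begin{pmatrix}1+O(\ell^{1/20-6/5})&O(\ell^{1/20-3/5})\\O(\ell^{1/20-3/5})&O(\ell^{1/20-1/2})\end{pmatrix}.$$
Its norm is therefore $1+O(\ell^{-11/10})$, and $T(s,t)$ is bounded in this region. Write $T_D$ and $T_{2D}$ as double Mellin integrals of $T(s,t)$, and shift both contours to real part $-1/40$. Both operators equal $T(0,0)+O(D^{-1/40})$.
\end{proof}

The next lemma is a version of the Combes--Thomas estimate \cite{CT}. It allows us to ignore what happens high in the cusp.

\begin{lemma}\label{CT}
Let $\ell_0$ be sufficiently large, let $D$ be a power of $2$, and put $\mathbf T=T_D(T'_D-\bp)$. On $\cH_0$ the operators $T_D$, $\mathbf T$ and $(1-\mathbf T)^{-1}$ are bounded uniformly in $D$. If $r\in\cH_0$ is supported on $\hgt\geq H^{1/3}$, then
$$\|\one_{\hgt\leq H^{1/4}}(1-\mathbf T)^{-1}r\|\ll H^{-c}\|r\|$$
for an absolute $c>0$.
\end{lemma}

\begin{proof}
Write $T_D=\be\be'+\sum_jS_j$ with $S_j=T_{2^j}-T_{2^{j-1}}$, and decompose $T_D'$ in the same way. We have $S_j=0$ unless $2^{j+2}\geq\ell_0$. Also $S_j$ changes heights by a factor at most $2^{O(j)}$, whereas $\be,\be',\bp$ preserve them.

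Give $S_j$ the weight $2^{j/80}$. By Lemmas \ref{gap} and \ref{TD}, the weighted sum of the norms of the terms of $\mathbf T$ is at most $\lambda+O(\ell_0^{-1/80})<1$. Expand $(1-\mathbf T)^{-1}$ into words in these terms. The words of weight greater than $H^c$ have total norm $O(H^{-c})$. If $c$ is small, the other words change heights by a factor less than $H^{1/12}$.
\end{proof}

\section{Construction of the automorphic form}

Let $H$ be large. Exponents written $O(1)$ are absolute, and $B$ is a constant that is sufficiently large in terms of these exponents and $\delta$. A quantity is \emph{small} if it is $O(H^{-c})$ for some $c>0$. We write $f\approx g$ if $f-g$ is small in the relevant norm.

We use the following observation repeatedly. Suppose $f$ is small in $\|\cdot\|_{X,Y}$ on $\hgt\leq H_1$, and $Y\leq X^2$. Then by \eqref{Ebound}, $E_X^\psi\Omega_Df$ is small on $\hgt\leq H_1D^{-O(1)}$, provided that $D$ is a sufficiently small power of $H$.

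A \emph{packet} is a sum $\sum_iF_i$ of $H^{O(1)}$ functions $F_i\in L^2(\Gamma(d_i)\bs G)$ that are $\Gamma_P$-invariant and supported on $\hgt\leq H^{O(1)}$, with $d_i,\|F_i\|\leq H^{O(1)}$. It is both a function on $G$ and a vector in $\cH$. A \emph{directional packet} at scale $Y$ is a sum $u=\sum_iF_i\,\psi_i(\sL/Y)$ with $\|\psi_i\|_{\rm Lip}\leq H^{O(1)}$. Expanding the square and applying Lemma \ref{equi}b) to $F_i\bar F_j$, we obtain for $Y\geq H^B$
\begin{equation}\label{compare}
c_1\|u\|_Y^2=\int_{1\leq|z|\leq2}\Big\|\sum_i\psi_i(z)F_i\Big\|^2dz+O(H^{-1}).
\end{equation}

\subsection{Step 1: The incidence operator}

\begin{lemma}\label{dirpack}
For $H^B\leq Y\leq H^{8B}$ there is a directional packet $u$ such that $\|(U-u)\one_{\hgt\leq H^2}\|_Y$ is small.
\end{lemma}

\begin{proof}
Fix a smooth radial $\psi_0$ with $\cR\psi_0=1$. Let $R=H^C$ with a large absolute $C$, and let $X=Y^2/R$. By \eqref{lam} and Lemma \ref{step}, $U\approx E_X^{\psi_0}\Omega_HV$ on $\hgt\leq H^2$.

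The function $\Omega_HV$ is a sum of $H^{O(1)}$ terms of norm at most $H^{O(1)}$. Each term is invariant under $\cN(\Z)$ and under $P'\cap\Gamma(d)$ for some $d\leq H^{O(1)}$ divisible by $M^2$. It suffices to approximate the contribution of one term with relative error $R^{-1/2}H^{O(1)}$.

Split the sum defining $E_X^{\psi_0}$ into cosets of $P\cap\Gamma(d)$, and fix $g$ in a fundamental domain for $\Gamma(d)$ with $\hgt(g)\leq H^2$. We are led to the operator
$$\mathbf If(\mathbf l)=\frac Y{X^2}\sum_{\mathbf l\mathbf x=0}f(\mathbf x).$$
Here $\mathbf x\equiv e_1$ and $\mathbf l\equiv e_3^\top\pmod d$ are primitive integer vectors with $X\leq|g^{-1}\mathbf x|\leq2X$ and $Y\leq|\mathbf lg|\leq2Y$. They carry the masses $X^{-3}$ and $Y^{-3}$. We have
$$\mathbf I\mathbf I^*h(\mathbf l)=RY^{-3}\sum_{\mathbf l'}\nu(\mathbf l,\mathbf l')h(\mathbf l'),$$
where $\nu$ counts the $\mathbf x$ lying on both lines. The diagonal has operator norm $O(1/R)$. Off the diagonal, $\nu$ is the number of integers $0\neq m\ll R$ such that
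$$\mathbf l\times\mathbf l'\equiv me_1\ ({\rm mod}\ md),\qquad(\mathbf l\times\mathbf l')/m\text{ is primitive},\qquad|m|X\leq|\mathbf lg\times\mathbf l'g|\leq2|m|X.$$

We modify $\nu$, using a parameter $T=H^{O(1)}$. Replace the second condition by $\sum_{t\leq T,\ mt\mid\mathbf l\times\mathbf l'}\mu(t)$. In the third, replace $\mathbf lg/Y$ by nearby points of a $1/T$-net, by means of a Lipschitz partition of unity $\psi_i$.

We count the pairs that are affected. In the coordinates of a reduced basis, the vectors $\mathbf l$ lie in a cube of side $Z=H^{O(1)}Y$. If $\mathbf l\times\mathbf l'\neq0$ has content at least $t$, then the two vectors span a plane whose primitive normal $v$ has length $\ll Z^2/t$. The number of such pairs is
$$\ll\sum_{|v|\ll Z^2/t}(Z^2/|v|)^2\ll Z^6/t.$$
The third condition changes only if $\mathbf l'g$ lies within $O(Y/T)$ of one of $O(R)$ cylinders determined by $\mathbf l$. This happens for at most $H^{O(1)}Y^6/T$ pairs.

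So the modification has Hilbert--Schmidt norm $\lle H^{O(1)}T^{-1/2}$, with an exponent independent of $T$. For large $T$ we obtain
$$\mathbf I\mathbf I^*=\mathbf K+O(1/R).$$
Here $\mathbf Kh$ is a combination of $H^{O(1)}$ functions $\one_{\mathbf l\equiv\mathbf l_0\,(mdt)}\psi_i(\mathbf lg/Y)$, with coefficients at most $H^{O(1)}\|h\|$.

Now put $h=(\mathbf I\mathbf I^*+1/R)^{-1}\mathbf If$. Then $\|h\|\leq R^{1/2}\|f\|$, and
$$\mathbf If=\mathbf I\mathbf I^*h+h/R=\mathbf Kh+O(R^{-1/2}\|f\|).$$
For $\gamma\in\Gamma(d)$, a function of $g$ and of $\mathbf l=e_3^\top\gamma$ modulo $mdt$ is a function of $\gamma g$ invariant under $\Gamma(|m|dt)$ and $P\cap\Gamma(d)$. Integrating over $g$ and summing over the cosets of $P\cap\Gamma(d)$ in $\Gamma_P$ completes the proof.
\end{proof}

\subsection{Step 2: Removing the direction and the scale}

\begin{lemma}\label{pack}
There are a packet $u$ and a mirror packet $v$, both supported on $\hgt\leq H$, such that
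$$\|U\one_{\hgt\leq H}-u\|_Y+\|V\one_{\hgt\leq H}-v\|'_Y$$
is small for all $H^B\leq Y\leq H^{4B}$. We have $\|u\|+\|v\|\lle1$. For a suitable power $D$ of $2$, the vectors $u-T_Dv$ and $v-T'_Du$ of $\cH$ are small on $\hgt\leq H^{1/2}$. Here $D\leq H^\eta$, where $\eta>0$ may be prescribed.
\end{lemma}

\begin{proof}
Let $X\leq H^{8B}$ and $Y\geq H^B$ satisfy
\begin{equation}\label{window}
Y^{2-\delta/2}\leq X\leq Y^{2-\delta/4}.
\end{equation}
By the mirror image of Lemma \ref{dirpack}, $V\approx\sum_iF_i\psi_i(\sx/X)$ on $\hgt\leq H^2$. Let $D$ be a sufficiently small power of $H$, and put
$$\Psi(z)=\one_{\hgt\leq H}\sum_i\psi_i(z)\,\be\Omega_DF_i.$$
For each fixed smooth $\psi$, Lemmas \ref{step} and \ref{equi}a) give
\begin{equation}\label{radon}
\cR\psi\cdot U\one_{\hgt\leq H}\approx\cR(\psi\Psi).
\end{equation}

For $z\in S^2$ let $\bar\Psi(z)=2\pi\int\psi_0(rz)\Psi(rz)\,r\,dr$. Let $\Psi_m(\sL)$ be the $m$-th Fourier coefficient of $\bar\Psi$ along the great circle in $\sL^\perp$. With $\psi=\psi_0$, \eqref{radon} reads $U\one_{\hgt\leq H}\approx\Psi_0$. With $\psi=\psi_0z_iz_j/|z|^2$, \eqref{radon} and \eqref{compare} show that $\Psi_2$ is small in $L^2(S^2,\cH)$.

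Spherical harmonics of different degrees contribute orthogonally to $\|\Psi_m\|^2$. For $m\in\{0,2\}$ the odd degrees contribute nothing. The part of degree $2j\geq m$ contributes its squared norm times $b_{j+m/2}b_{j-m/2}$, where $b_j=4^{-j}\binom{2j}j$; this is the normalized value of $|Y_{2j}^m|^2$ on the equator. Since $b_{j+1}b_{j-1}\geq b_j^2$, the function $\Psi_0$ differs from its mean value by at most $\|\Psi_2\|$.

Hence $U\one_{\hgt\leq H}$ is approximated by the mean value of $\bar\Psi$ over $S^2$. This is a packet, and it is the same for all $Y$ in the window \eqref{window}. We cover $[H^B,H^{4B}]$ by $O(1/\delta)$ overlapping windows. By \eqref{compare} the packets for neighbouring windows differ by a small amount, so one packet $u$ serves for all of them. The same argument gives $v$.

The norm bound follows from \eqref{Unorm} and \eqref{compare}. Finally, apply Lemmas \ref{step} and \ref{equi}a) once more, with $Y=H^B$, $X=Y^{2-\delta/2}$ and a smaller $D$. This gives $u\approx E_X^{\psi_0}\Omega_Dv\approx T_Dv$ on $\hgt\leq H^{1/2}$, and we conclude by \eqref{compare} and symmetry.
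\end{proof}

\subsection{Step 3: Passing to the limit}

Let $\psi$ be as in Theorem \ref{thm2}, and split its support into dyadic shells. By Cauchy--Schwarz, Lemma \ref{pack} and Lemma \ref{equi}b),
$$\one_{\hgt\leq H}\Theta^\psi_YU_W\approx\bp u\quad\text{in }L^2(\Gamma\bs G),\qquad H^{2B}\leq Y\leq H^{3B}.$$
Apply this with $H,H^{3/2},H^{9/4},\ldots$ and sum the errors. We see that $c_1^{-1}\Theta_Y^\psi U_W$ converges in $L^2_{\rm loc}$ to a limit $F_W$ independent of $\psi$, and that
\begin{equation}\label{Fu}
c_1F_W\one_{\hgt\leq H}\approx\bp u.
\end{equation}
In particular $\int_{\hgt\leq H}|F_W|^2\lle1$.

Right translation by $h\in G$ replaces $W$ by $\pi(h)W$ and $\psi(z)$ by $\psi(zh)$. So $W\mapsto F_W$ is equivariant. It is continuous by the Banach--Steinhaus theorem, and hence takes values in smooth functions. The element $n_{13}(1/M)$ normalizes $\Gamma$ and $\Gamma_P$, fixes $\sL$, and multiplies $U$ by $e(k_0/M)$. Thus $F\in\cA$.

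\subsection{Step 4: Injectivity}

Suppose $F=0$. By Lemma \ref{cas} we can choose $W$ and $f_0\in C_c^\infty(G)$ with $W_1=\pi(\mathfrak c)\pi(f_0)W\neq0$. The operator $\varrho=\rho(\mathfrak c)\rho(f_0)$ is right convolution by a compactly supported function. It is bounded, commutes with left translations, and changes $\hgt$ and $|\sL|$ by bounded factors.

Let $u,v,D$ be as in Lemma \ref{pack} for the vector $W$, with $\eta$ sufficiently small. We have
$$(1-\mathbf T)u=(u-T_Dv)+T_D(v-T'_Du)+T_D\bp u.$$
By Lemma \ref{pack} and \eqref{Fu}, each of $u-T_Dv$, $v-T'_Du$ and $\bp u$ is the sum of a small vector and a vector supported on $\hgt\geq H^{1/2}$. Apply $\varrho$, and use \eqref{gen} and the boundedness of $T_D$ on $\cH_0$. We obtain
$$(1-\mathbf T)\varrho u=r_1+r_2,\qquad r_1,r_2\in\cH_0,$$
where $r_1$ is small and $r_2$ is supported on $\hgt\geq H^{1/3}$. Since $\|u\|\lle1$, also $\|r_2\|\lle1$.

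By Lemma \ref{CT}, $\varrho u$ is small on $\hgt\leq H^{1/4}$. By \eqref{compare} and Lemma \ref{pack}, the function $U_{W_1}=\varrho U_W$ is therefore small on $\hgt\leq H^{1/4}$ at the scale $Y_0=H^{2B}$.

It remains to remove the restriction on the height. Write $U,V$ for $U_{W_1},V_{W_1}$, and put $Y_{i+1}=Y_i^{1/(2-\delta/2)}$. Suppose that $U$ is small at scale $Y_i$ on the set where $\lambda_2\leq Y_i^{4/3}$ and $\hgt\leq H_i$. By \eqref{lam} and \eqref{boxnorm}, it is then small in $\|\cdot\|_{Y_{i+1},Y_i}$ on $\hgt\leq H_i$. The mirror image of Lemma \ref{step} shows that $V$ is small at scale $Y_{i+1}$ on the set where $\lambda_2'\leq Y_{i+1}^{4/3}$ and $\hgt\leq H_{i+1}$. Here $H_i/H_{i+1}$ is an arbitrarily small power of $H$. The same holds with $U$ and $V$ exchanged.

After a bounded number of steps we have $Y_i\leq H^{1/100}$ and $H_i\geq H^{1/5}$. From then on the height restriction is vacuous, by Subsection \ref{sec21}. Since $H$ is arbitrary, two consecutive steps give the hypothesis of Lemma \ref{vanish}. So $\alpha=\beta=0$, and Theorem \ref{thm2} is proved.

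\section{Proof of Theorem \ref{thm1} and Corollary \ref{cor}}

\emph{Part a).} Theorem \ref{thm2} gives a linear injection $\cS\to\cA$. Since $\cA$ is finite-dimensional, the injection $\cA\to\cS$ of Lemma \ref{Cinj} is bijective. So the pair of Lemma \ref{inS} comes from some $F\in\cA$. The function
$$g\mapsto\sum_{j\bmod M}F_W\big(\gamma_{k_0,1}^{-1}n_{12}(j)g\big)$$
is invariant under $\Gamma(M^2)$ and $\cN(\Z)$. Its Fourier coefficient at $e(nx_{12}+x_{23})$ is $M\phi_{Mn}(g)=a(n)n^{-1}W(\diag(n,1,1)g)$, as required.

\emph{Part b).} Take $W\neq0$ finite under ${\rm O}(3)$. Extend the form of part a) to an adelic form $\mathbf F$ of principal level $M^2$ that is right invariant under $\diag(\hat\Z^\times,1,1)$. It generates a finite-dimensional module under the Hecke algebra away from $M$. Let $\mathsf T_n$ be the Hecke operators whose eigenvalues are the standard Dirichlet coefficients. A suitably normalized Whittaker coefficient $\mathcal W$ satisfies $\mathcal W(\mathsf T_n\mathbf F)=a(n)$ for $(n,M)=1$.

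For a multiple $S$ of $M$, let $\mathcal E_S$ be the span of the $\mathsf T_n$ with $(n,S)=1$, acting on this module. Choose $S$ such that $\dim\mathcal E_S$ is minimal. Then $\mathcal E_S=\mathcal E_{Sm}$ for all $m$. Hence $\mathcal E_S$ is an algebra, and
$$\mathcal W(\mathsf T_mE\mathbf F)=a(m)\mathcal W(E\mathbf F)\qquad\text{for }E\in\mathcal E_S,\ (m,S)=1.$$
So $\mathsf T_n\mapsto a(n)$ is a character of $\mathcal E_S$. It occurs as the system of eigenvalues of a Hecke eigenform. Let $\Pi$ be the isobaric representation with the same Satake parameters.

\emph{Part c).} Choose a $\delta$-good $\chi$ whose conductor is prime to $S$, and divide \eqref{FE} by the functional equation of $L(s,\Pi\otimes\chi)$. We find that the product, over $p\mid S$ and $\infty$, of the quotients of the local gamma factors has no zeros or poles.

The divisor of the quotient at $p$ has period $2\pi i/\log p$, and the divisor at $\infty$ lies on finitely many horizontal lines. Since the periods are incommensurable, each quotient at a finite prime has no zeros or poles. The gamma factor of a tempered unramified representation has three zeros in the variable $p^{-s}$, counted with multiplicity. These must then be poles of $L(s,\Pi_p)$. So the Euler factors agree, and $\Pi_p$ is unramified because its Euler factor has degree three.

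\emph{The corollary.} The coefficients of $L(s,\theta)$ are bounded by a divisor function. The twists unramified at the ramified primes of $\theta$ satisfy \eqref{FE}, with $\omega=\det\theta$, with $N$ the Artin conductor, and with $\pi$ induced from $(3+\theta(c))/2$ trivial and $(3-\theta(c))/2$ sign characters.

By Brauer's theorem, for large $q$ we have $L(s,\theta\otimes\chi)=f_1/f_2$, where $f_1,f_2$ are entire products of Hecke $L$-functions. They are at most $(q(1+|s|))^{O_\theta(1)}$ in $|\Re s|\leq12$, and $|f_2(2+it)|\gg1$.

Suppose the completed $L$-function has no pole with $|\Im s|\leq q^\varepsilon$. Apply the Poisson--Jensen formula on discs of radius $10$ about $2+it$. It gives $|L(s,\theta\otimes\chi)|\leq q^{O_{\theta,\varepsilon}(1)}$ for $|\Re s-1/2|\leq1$ and $|\Im s|\leq q^{\varepsilon/2}$. So $\chi$ is $\varepsilon/2$-good if $q$ is large. If the second alternative of the corollary fails for some $\varepsilon$, then Theorem \ref{thm1}b) applies and gives the first.

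\end{document}
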